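# The Osgood criterion for regularization by fractional noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine exactly how rough the drift in $dX=b(t,X)\,dt+dB$ may be on the Hölder–Besov scale, for a fractional Brownian motion $B$ of any Hurst index $H\in(0,1)$ and in any dimension. Suppose that the $k$-th Littlewood–Paley block of $b$ has size at most $a_k2^{-k(1-1/(2H))}$, with $(a_k)$ nondecreasing and doubling. Then path-by-path uniqueness from all initial points holds for every such drift if and only if $\sum_k 1/(ka_k^2)=\infty$. In particular, it holds at the Catellier–Gubinelli endpoint. When the series converges and $d\ge2$, an explicit time-independent, divergence-free drift has weak solutions but no strong solution, from every initial point.

## 1. Introduction

Let $B$ be a $d$-dimensional fractional Brownian motion (fBm) on $[0,1]$ with Hurst index $H\in(0,1)$, and consider
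$$dX_t=b(t,X_t)\,dt+dB_t. \tag{1.1}$$
For $\varphi=X-B$ this is the nonlinear Young equation $d\varphi_t=T(dt,\varphi_t)$ in the Hölder medium $T_t(x)=\int_0^tb(r,x+B_r)\,dr$, in the sense of Hu–Lê [HL] and Catellier–Gubinelli [CG]. The uniqueness theorems of that theory require the medium to be differentiable in space.

The basic question is how rough $b$ can be before uniqueness is lost. Without noise, the answer is Osgood's criterion. We find the corresponding criterion with noise. Throughout,
$$\alpha=1-\frac1{2H},\qquad \mathcal C^\gamma=B^\gamma_{\infty,\infty}.$$

### 1.1 Previous results

*Uniqueness.* For $H=1/2$ and bounded $b$, strong well-posedness is due to Zvonkin [Z] and Veretennikov [V], and path-by-path uniqueness to Davie [D]. For general $H$, Catellier and Gubinelli [CG] proved path-by-path uniqueness for $b\in\mathcal C^\gamma$ with $\gamma>\alpha$. Galeati and Gerencsér [GG] developed the full theory for time-dependent drifts. Drifts in Lebesgue spaces are treated in [KR, BLM].

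For $H\le 1/2$, Butkovsky and Mytnik [BM] proved uniqueness in law when $\gamma>\frac12-\frac1{2H}$. In dimension one, uniqueness among adapted solutions is known in some further cases [BC, ART, BM].

*Non-uniqueness.* Hess-Childs and Rowan [HR] recently showed that for $d=2$, $H\ge1/2$ and $\gamma<\alpha$, pathwise uniqueness fails for some $b\in L^\infty_t\mathcal C^\gamma$. Their drifts are randomly generated, depend on time, and are smooth for $t>0$. For $H<1/2$ they prove an instability estimate. Luo and Zhao [LZ] give a time-dependent Brownian example in $L^\infty_tL^d_x$.

To our knowledge, the endpoint $\gamma=\alpha$ was open. So was the sharpness of $\alpha$ for time-independent drifts, which is the setting of [CG].

### 1.2 Results

A *weight* is a nondecreasing sequence $(a_k)_{k\ge0}$ with $a_0\ge1$ and $\sup_k a_{2k}/a_k<\infty$. Weights grow at most polynomially, and
$$A_n:=\sum_{k=1}^na_k^2\asymp na_n^2 .$$

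Let $b=\sum_{k\ge0}b_k$ be the Littlewood–Paley decomposition in $x$. The block $b_k$ has spectrum in $\{2^{k-1}\le|\xi|\le2^{k+1}\}$, or in $\{|\xi|\le 2\}$ if $k=0$. Put $b^N=\sum_{k\le N}b_k$ and $b^\infty=b$. Let $\mathcal B_a$ be the space of drifts, measurable in time, with
$$\sup_{t,k}\ a_k^{-1}2^{\alpha k}\|b_k(t,\cdot)\|_\infty<\infty .$$
For $a\equiv1$ this is $L^\infty_t\mathcal C^\alpha$. For every weight, $\mathcal B_a\subset L^\infty_t\mathcal C^\gamma$ for all $\gamma<\alpha$.

Given a path of $B$, a *solution* on $[s,1]$ is a path $X$ such that $\varphi=X-B$ is Hölder continuous of some order greater than $1/2$ and
$$\varphi_t=\varphi_s+\lim_{N\to\infty}\int_s^tb^N(r,X_r)\,dr\qquad\text{for all }t .$$
For $H>1/2$ this is the classical notion. In general it is the nonlinear Young notion (Lemma 3.1).

We call $B$ an *$(\mathcal F_t)$-fBm* if it is adapted and, for each $s$, is conditionally independent of $\mathcal F_s$ given $B|_{[0,s]}$. A *weak solution* is an adapted process that is almost surely a solution, on a filtered space carrying an $(\mathcal F_t)$-fBm. It is *strong* if it is a measurable function of $B$.

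**Theorem A.** *Let $H\in(0,1)$ and $d\ge1$, and let $a$ be a weight with*
$$\sum_{k\ge1}\frac1{k\,a_k^2}=\infty. \tag{1.2}$$
*Let $b\in\mathcal B_a$. Then almost surely, for every $(s,x)$, equation (1.1) has exactly one solution with $X_s=x$. It is the uniform limit of the solutions with drift $b^N$, and hence is strong. These solutions form a flow of homeomorphisms.*

**Theorem B.** *Let $H\in(0,1)$, let $a$ be a weight for which (1.2) fails, and put*
$$f(y)=\sum_{k\ge1}a_k2^{-\alpha k}\sin(2^ky).$$

*(i) Let $d\ge2$ and $b(x)=(f(x_2),f(x_1),0,\dots,0)$. For every $x$ there is a weak solution with $X_0=x$. For every such weak solution and every $t>0$, the conditional law of $X|_{[0,t]}$ given $B$ almost surely has no atoms. Consequently there is no strong solution, pathwise uniqueness fails, and almost every path of $B$ admits uncountably many solutions from $x$.*

*(ii) Let $d=1$ and $b=-f$. For almost every path of $B$ there is an initial point, depending on the path, from which (1.1) has more than one solution.*

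The drifts in Theorem B belong to $\mathcal B_a$, so (1.2) is necessary and sufficient. We record three consequences.

1. For $d\ge2$ and every $H$, strong well-posedness holds for all time-independent $b\in\mathcal C^\gamma$ **if and only if $\gamma\ge 1-\frac1{2H}$**.
2. For Brownian motion it holds on all of $L^\infty_tB^0_{\infty,\infty}$. This space contains the bounded drifts as well as distributions that are not functions.
3. For $H>1/2$, consider bounded drifts with modulus of continuity $O\big(r^\alpha(\log\log\frac1r)^\theta\big)$. They correspond to $a_k\asymp(\log k)^\theta$. Noise restores uniqueness for all of them if and only if $\theta\le 1/2$.

### 1.3 The mechanism

The noise averages the block $b_k$ over times $\tau_k=2^{-k/H}$. Along a solution, $\int\nabla b_k(X_r)\,dr$ behaves like a Brownian motion of variance $a_k^2$, and different blocks are nearly orthogonal. Two solutions at distance $2^{-n}$ feel the blocks $k\le n$, so the logarithm of their distance moves at speed $A_n$. The time needed to come apart from distance zero is therefore $\sum_n1/A_n$.

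This is the picture familiar from Brownian vector fields [LR]. Here, however, the field is deterministic, all scales act at once, and the motion is not Markov. Proposition 4.2 recovers the rate $A_n$ with no logarithmic loss, and both theorems rest on it.

We borrow several ideas. The dyadic recursions are a form of stochastic sewing [L1]. Conditional regularity of $\varphi$ comes from [G, GG]. John–Nirenberg estimates and iterated integrals of the linearized equation are used in [L2, BLM]. The telescoping argument in Section 5 is Shaposhnikov's [S].

## 2. Oscillation estimates

Write $\mathbb E_s$, $\mathbb P_s$ and $\operatorname{Var}_s$ for conditioning on $\mathcal F_s$, and put
$$\|\xi\|_{p|s}=\operatorname{ess\,sup}\,(\mathbb E_s|\xi|^p)^{1/p}.$$
We read $\mathbb E_s\varphi_t$ as $\varphi_s+\mathbb E_s(\varphi_t-\varphi_s)$. Matrices carry the Frobenius norm. Unless stated otherwise, $h=t-s$. Fix $\beta$ with
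$$\max(H,\tfrac12)<\beta<\min(1,H+\tfrac12).$$
Constants $c,C$ may depend on $H,d,\beta$, the weight and the norm of $b$.

With $\tau_k=2^{-k/H}$, Bernstein's inequality gives
$$2^{-jk}\|\nabla^jb_k\|_\infty\le Ca_k\tau_k^{H-1/2}\quad(j=0,1,2). \tag{2.1}$$
In particular $\|\nabla b_k\|_\infty\le Ca_k\tau_k^{-1/2}$.

The process $B-\mathbb E_uB$ is Gaussian, has i.i.d. components, and is independent of $\mathcal F_u$. For $u<r\le r'$,
$$\|\mathbb E_u(B_{r'}-B_r)\|_{L^2}\le C(r'-r)(r-u)^{H-1}, \tag{2.2}$$
$$\operatorname{Var}_u(\xi\cdot B_r+\xi'\cdot B_{r'})\ge c|\xi+\xi'|^2(r-u)^{2H}+c|\xi'|^2(r'-r)^{2H}. \tag{2.3}$$
Indeed, the Mandelbrot–van Ness representation gives (2.2) and $\operatorname{Var}_uB^1_r\ge c(r-u)^{2H}$. Let $S^2$ be the variance in (2.3). Conditioning on $\mathcal F_r$ gives $S\ge c|\xi'|(r'-r)^H$. The triangle inequality gives $S\ge c|\xi+\xi'|(r-u)^H-|\xi'|(r'-r)^H$. Together these prove (2.3).

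A *$k$-block* is a measurable complex function $F(r,x)$ with $|F|\le1$ whose spectrum in $x$ lies in $\{2^{k-2}\le|\xi|\le2^{k+2}\}$, or in $\{|\xi|\le4\}$ if $k=0$. Let $\mathcal P_\lambda$ be convolution with the Gaussian of covariance $\lambda\,\mathrm{Id}$. For $0\le\lambda\le1$, every $k$-block satisfies [BCD, Lemmas 2.1 and 2.4]
$$\|\mathcal P_\lambda F\|_\infty+2^{-k}\|\nabla\mathcal P_\lambda F\|_\infty\le Ce^{-c4^k\lambda}. \tag{2.4}$$

**Lemma 2.1 (John–Nirenberg).** *Let $\xi$ be a continuous adapted process on $[s,t]$ in a separable metric space. Suppose that $\mathbb P_r(\operatorname{dist}(\xi_r,\xi_t)>\lambda)\le\frac14$ for all $r$. Then for all integers $j\ge 0$,*
$$\mathbb P_s\big(\sup_r\operatorname{dist}(\xi_s,\xi_r)\ge3j\lambda\big)\le3^{-j}.$$

*Proof.* The hypothesis extends to stopping times, by discrete approximation from above and Fatou's lemma. Let $\sigma_0=s$, and let $\sigma_{j+1}$ be the first time after $\sigma_j$ at which $\xi$ is at distance $3\lambda$ from $\xi_{\sigma_j}$. On $\{\sigma_{j+1}\le t\}$, the hypothesis at $\sigma_{j+1}$ shows that $\operatorname{dist}(\xi_{\sigma_j},\xi_t)\ge2\lambda$ with conditional probability at least $3/4$. The hypothesis at $\sigma_j$ then gives $\frac34\mathbb P_s(\sigma_{j+1}\le t)\le\frac14\mathbb P_s(\sigma_j\le t)$. ∎

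**Lemma 2.2.** *Let $F$ be a $k$-block. Let $X=B+\varphi$ be continuous and adapted, with*
$$2^k\|\varphi_r-\mathbb E_u\varphi_r\|_{1|u}\le\eta\,\big(1+(r-u)/\tau_k\big)^2\qquad(s\le u\le r\le t).$$
*Then*
$$|\mathbb E_sF(t,X_t)|\le C\big(e^{-c(h/\tau_k)^{2H}}+\eta\big),\qquad \Big|\mathbb E_s\int_s^tF(r,X_r)\,dr\Big|\le C(h\wedge\tau_k+\eta h), \tag{2.5}$$
$$\Big\|\sup_{t'\in[s,t]}\Big|\int_s^{t'}F(r,X_r)\,dr\Big|\Big\|_{p|s}\le C_p\big(h\wedge\sqrt{\tau_kh}+\eta h\big). \tag{2.6}$$

*Proof.* Let $\lambda(u)=\operatorname{Var}_uB^1_t$ and $\Gamma_u=\mathcal P_{\lambda(u)}F(t,\mathbb E_uX_t)$. Then $\Gamma_t=F(t,X_t)$ and $|\Gamma_s|\le Ce^{-c(h/\tau_k)^{2H}}$. For $u<u'$,
$$\Gamma_u=\mathbb E_u\mathcal P_{\lambda(u')}F(t,\mathbb E_{u'}B_t+\mathbb E_u\varphi_t).$$
Hence (2.4) gives
$$|\mathbb E_u\Gamma_{u'}-\Gamma_u|\le C\eta\,e^{-c((t-u')/\tau_k)^{2H}}\big(1+(t-u)/\tau_k\big)^2 .$$
Sum this along the times $t$ and $s\vee(t-2^j\tau_k)$, $j\ge0$. This proves the first bound in (2.5), and integration gives the second.

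Let $q(h')$ be the supremum of $\|\int_u^{u+h'}F\|_{2|u}$ over subintervals of length $h'$. Bisect an interval and centre the second half at the midpoint. By orthogonality,
$$q(2h')\le\sqrt2\,q(h')+C(\tau_k+\eta h').$$
Also $q(h')\le h'$. Divide by $\sqrt{2h'}$ and iterate from a scale in $(\tau_k/2,\tau_k]$. This gives $q(h')\le C(h'\wedge\sqrt{\tau_kh'}+\eta h')$. Chebyshev's inequality and Lemma 2.1 now yield (2.6). ∎

## 3. Existence and regularity of solutions

In Sections 3 and 4, $a$ is any weight and $b\in\mathcal B_a$. Put $T^N_{s,t}(x)=\int_s^tb^N(r,x+B_r)\,dr$.

**Lemma 3.1.** *There is $\kappa\in(0,1/2)$ such that the following holds for almost every path of $B$. The fields $T^N$ converge locally uniformly to a field $T$. For each $R$ there is $C=C(B,R)$ such that every solution $B+\varphi$ with drift $b^N$, $N\le\infty$, started at any time $s_0$ with $|\varphi_{s_0}|\le R$, satisfies*
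$$|\varphi_t-\varphi_s|\le Ch^\beta,\qquad|\varphi_t-\varphi_s-T_{s,t}(\varphi_s)|\le C(h\vee2^{-N})^{1+\kappa}. \tag{3.1}$$
*Conversely, (3.1) with $N=\infty$ implies that $B+\varphi$ is a solution.*

*Proof.* Let $S^k_{s,t}(x)=\int_s^tb_k(r,x+B_r)\,dr$. Almost surely, for every $\varepsilon>0$,
$$|S^k_{s,t}(x)|+2^{-k}|\nabla S^k_{s,t}(x)|\le C_\varepsilon(B)\,(1+|x|)^\varepsilon\,2^{\varepsilon k}\,\tau_k^{H-1/2}\big(h\wedge\sqrt{\tau_kh}\big).$$
For $h\le\tau_k$ this follows from (2.1). For $s,t\in\tau_k\mathbb Z$ and $x\in2^{-k}\tau_k\mathbb Z^d$, it follows from (2.6) with $\eta=0$ and $p$ large, and the Borel–Cantelli lemma. The remaining cases follow by rounding to these grids, using (2.1).

Sum over $k$ and write $T^\infty=T$. For $\nu\in(0,1)$, $\varepsilon>0$, $\rho\ge1$ and $|x|,|y|\le\rho$ we obtain, uniformly in $N\le\infty$,
$$|T^N_{s,t}(x)|\le C\rho^\varepsilon h^\beta,\qquad |T^N_{s,t}(x)-T^N_{s,t}(y)|\le C\rho^\varepsilon\sqrt h\,|x-y|^\nu,$$
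$$|T_{s,t}(x)-T^N_{s,t}(x)|\le C\rho^\varepsilon\sqrt h\,2^{-\nu N}.$$

Let $\varphi$ be $\gamma$-Hölder with $\nu\gamma>1/2$. By the sewing lemma [HL, §2.1], the Riemann sums $\sum_i T^N_{t_i,t_{i+1}}(\varphi_{t_i})$ converge to an integral satisfying
$$\Big|\int_s^tT^N(dr,\varphi_r)-T^N_{s,t}(\varphi_s)\Big|\le C(1+\|\varphi\|_\infty)^\varepsilon[\varphi]_\gamma^\nu\,h^{1/2+\nu\gamma}.$$
For finite $N$ this integral equals $\int_s^tb^N(r,B_r+\varphi_r)\,dr$. The Riemann sums converge uniformly in $N$, so the integrals converge to the one with $N=\infty$.

Thus solutions are exactly the solutions of the nonlinear Young equation, and they are all $\beta$-Hölder. This also proves the converse statement.

Finally fix $\nu$ with $\kappa:=\nu\beta-\frac12>0$, and take $\varepsilon<1-\nu$. For a solution the estimates give $[\varphi]_\beta\le C(1+[\varphi]_\beta)^{\nu+\varepsilon}$. Hence $[\varphi]_\beta\le C$, and (3.1) follows. ∎

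By Arzelà–Ascoli, the solutions with drift $b^N$ from any $(s,x)$ are precompact, and every limit point is a solution.

**Lemma 3.2.** *For any $x,y$ there are weak solutions from $x$ and from $y$ on a common filtered space with a common noise.*

*Proof.* Let $X^N,Y^N$ be the solutions with drift $b^N$. By (3.1), $(B,X^N,Y^N)$ is tight. Take a subsequence converging in law. The law of $B$ does not depend on $N$, so the convergence holds jointly with any measurable function of $B$. Hence (3.1) passes to the limit. So does the independence of $B-\mathbb E[B\mid B|_{[0,s]}]$ from $(B,X^N,Y^N)|_{[0,s]}$. This independence says that $B$ is an fBm for the joint filtration. ∎

**Lemma 3.3.** *Every weak solution $X=B+\varphi$ on $[s_0,1]$ with drift $b^N$, $N\le\infty$, satisfies*
$$\|\varphi_t-\varphi_s\|_{2|s}\le Ch^\beta,\qquad\|\varphi_t-\mathbb E_s\varphi_t\|_{2|s}\le Ca_k(h\vee\tau_k)^{H+1/2}\quad\text{for all }k. \tag{3.2}$$
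*The constant is deterministic and does not depend on $N$ or on the solution.*

*Proof.* Lemma 3.1 also holds for a slightly larger $\beta$. So the $\beta$-Hölder seminorm of $\varphi$ on $[s_0,t]$ is continuous in $t$ and starts at zero. Let $\varphi^R$ be $\varphi$ stopped when this seminorm reaches $R$.

On a fixed interval of length $h_1$, let $\Lambda\le R$ be the best constant in $\|\varphi^R_t-\varphi^R_s\|_{2|s}\le\Lambda h^\beta$. Lemma 2.2 with $\eta=2\Lambda\tau_k^{\beta-H}$ gives
$$\Big\|\sup_{t'\in[s,t]}\Big|\int_s^{t'}b_k(r,B_r+\varphi^R_r)\,dr\Big|\Big\|_{2|s}\le Ca_k\Big(\tau_k^{H-1/2}\big(h\wedge\sqrt{\tau_kh}\big)+\Lambda\tau_k^{\beta-1/2}h\Big). \tag{3.3}$$
Summing over $k$ gives $\Lambda\le C(1+\Lambda h_1^{1-\beta})$. Thus $\Lambda\le2C$ for a small fixed $h_1$. Letting $R\to\infty$ and concatenating intervals proves the first bound in (3.2). It follows that (3.3) holds for $\varphi$ itself, with $\Lambda=C$.

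Now let $h\le\tau_j$. Since $\beta>H$, (3.3) shows that the blocks $k>j$ contribute at most $Ca_j\tau_j^{H+1/2}$ to $\|\varphi_t-\mathbb E_s\varphi_t\|_{2|s}$. For $k\le j$ and $r\in[s,t]$,
$$\|b_k(r,X_r)-\mathbb E_sb_k(r,X_r)\|_{2|s}\le\|\nabla b_k\|_\infty\|X_r-\mathbb E_sX_r\|_{2|s}\le Ca_k\tau_k^{-1/2}h^H .$$
So these blocks also contribute at most $Ca_j\tau_j^{H+1/2}$. If $h\le\tau_k$, take $j=k$. Otherwise take $j<k$ with $\tau_{j+1}<h\le\tau_j$. ∎

Call a continuous adapted process $X=B+\varphi$ *regular* if it satisfies (3.2). Convex combinations of regular processes are regular. **For a regular process, Lemma 2.2 holds with $\eta=Ca_k\sqrt{\tau_k}$.**

## 4. The linearized equation

In this section $N$ is a large integer, $A=A_N$, and
$$\delta_k=N^{1/H}\tau_k,\qquad\text{so that}\qquad 4^k\delta_k^{2H}=N^2 .$$
A $k$-block $F$ and an $l$-block $G$ are *non-resonant* if $x\mapsto F(r,x+y)G(r',x+y')$ is a $(k\vee l)$-block for all $r,r',y,y'$.

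**Lemma 4.1.** *Let $X,X'$ be regular. Let $F$ be a $k$-block and $G$ an $l$-block, with $k,l\le N$. For $h\le a_N^{-2}$ put*
$$\mathcal I=(\tau_k\tau_l)^{-1/2}\,\mathbb E_s\iint_{s<r<r'<t}F(r,X_r)\,G(r',X'_{r'})\,dr\,dr' .$$

*(a) $|\mathcal I|\le Ch$.*

*(b) The region $r'-r>\delta_l$ contributes at most $Ca_Nh^{3/2}$ to $|\mathcal I|$.*

*(c) If $F,G$ are non-resonant and $\tau_{k\vee l}\le h^2$, then $|\mathcal I|\le N^{C_1}h^{3/2}$ for a constant $C_1$.*

*Proof.* By (2.6), the integral of $F$ over an interval of length $h'\le h$ has conditional $L^2$ norm at most $C\sqrt{\tau_kh'}$.

(a) Bisect $[s,t]$ repeatedly. The triangle is the union of the squares $I_1\times I_2$, where $I_1,I_2$ are the two halves of a dyadic subinterval. Condition at the midpoint and apply (2.5) to $G$. This gives
$$|\mathcal I|\le \frac{C}{\sqrt{\tau_k\tau_l}}\sum_{h'=h/2,\,h/4,\dots}\frac h{h'}\sqrt{\tau_kh'}\,\big(h'\wedge\tau_l+a_N\sqrt{\tau_l}\,h'\big)\le Ch .$$

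(b) Condition at time $r'-\delta_l$. By (2.5), $|\mathbb E_{r'-\delta_l}G(r',X'_{r'})|\le Ca_N\sqrt{\tau_l}$. Multiply by $C\sqrt{\tau_kh}$ and integrate in $r'$.

(c) By (b) it suffices to treat the region $r'-r\le\delta_l$. Its area is at most $h(h\wedge\delta_l)\le h^{3/2}\sqrt{\delta_l}$. Put $j=k\vee l$. We make three modifications, each of which changes $\mathcal I$ by at most $N^Ch^{3/2}$.

First, replace $\varphi'_{r'}$ by $\mathbb E_{u'}\varphi'_{r'}$, where $u'=s\vee(r'-2\delta_l)$. By (3.2), this changes $G$ by at most $N^C\sqrt{\tau_l}$ in $\|\cdot\|_{2|s}$. Integrate $F$ in $r$ first, and apply Cauchy–Schwarz with the bound $C\sqrt{\tau_kh}$.

Second, discard the set $r<s+\delta_j$. Its area is at most $\delta_j\sqrt{h\delta_l}\le N^C\sqrt{\tau_k\tau_l}\,h^{3/2}$, because $\tau_j\le h^2$.

Third, replace $\varphi_r$ by $\mathbb E_u\varphi_r$, where $u=r-\delta_j$. This changes $F$ by at most $N^C\sqrt{\tau_j}$ in $\|\cdot\|_{1|s}$, and we multiply by the area of the region.

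Since $u\ge u'$, the integrand is now $F(r,B_r+y)G(r',B_{r'}+y')$ with $\mathcal F_u$-measurable $y,y'$. By (2.3), the conditional law of $(B_r,B_{r'})$ given $\mathcal F_u$ is that of $(U+\Gamma,U'+\Gamma)$, where $\Gamma$ is a centred Gaussian of covariance $c\delta_j^{2H}\mathrm{Id}$ independent of $(U,U')$. Integrate out $\Gamma$. Non-resonance and (2.4) bound the conditional expectation by $Ce^{-cN^2}$, which proves (c). ∎

Let $X,Y$ be regular, and put $X^\theta=(1-\theta)X+\theta Y=B+\varphi^\theta$. Define
$$m(r)=\int_0^1\nabla b^N(r,X^\theta_r)\,d\theta,\qquad J_{s,t}=\mathrm{Id}+\int_s^tm(r)J_{s,r}\,dr,$$
$$D_{s,t}=J_{s,t}-\mathrm{Id},\qquad M_{s,t}=\int_s^tm(r)\,dr,\qquad\mathbb M_{s,t}=\int_s^tm(r)M_{s,r}\,dr .$$
Put $K=Na_N$ and $h_*=N^{-C_0}$, where the constant $C_0$ is so large that
$$\big(N^{C_1+2}a_N^2+K^3\big)\sqrt{h_*}\le N^{-1}. \tag{4.1}$$

**Proposition 4.2.** *Let $q_1(h)=\sup_s\|D_{s,s+h}\|_{2|s}$.*

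*(a) We have*
$$q_1(h)\le C\begin{cases}a_N\tau_N^{-1/2}h,&h\le\tau_N,\\ K\sqrt h,&h\le h_*,\\ \sqrt{Ah},&h_*\le h\le c/A.\end{cases}$$

*(b) If $t-s\le h$ and $N^{-1}\le Ah\le c_p$, then $\|D_{s,t}\|_{p|s}\le C_p\sqrt{Ah}$.*

*(c) Let $h=t-s\in[h_*,c/A]$. Bisect $[s,t]$ repeatedly into intervals $I$ of length $h_0\in[h_*,2h_*)$. Then*
$$\mathbb E_sD_{s,t}=\mathbb E_sM_{s,t}+\sum_I\mathbb E_s\mathbb M_I+O(\mathcal E),\qquad\mathbb E_sD_{s,t}^{\otimes2}=\sum_I\mathbb E_sM_I^{\otimes2}+O(\mathcal E),$$
*where $\mathcal E=Ah\,\big(N^{-1/2}\log N+\sqrt{Ah}\big)$.*

*Proof.* Let $q_2(h),\mu_1(h),\mu_2(h),\mu_3(h)$ be the suprema, over intervals of length $h$, of
$$\|D-M\|_{2|s},\qquad\|\mathbb E_sM\|_\infty,\qquad\|\mathbb E_s(D-M)\|_\infty,\qquad\|\mathbb E_s(D-M-\mathbb M)\|_\infty .$$
Summing (2.5) over the blocks gives
$$\mu_1(h)\le C\sum_{k\le N}\big(a_k\tau_k^{-1/2}(h\wedge\tau_k)+a_k^2h\big)\le C(a_N\sqrt h+Ah). \tag{4.2}$$

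*Doubling inequalities.* Let the subscripts $1,2$ refer to the two halves of an interval. Then
$$D=D_1+D_2+D_2D_1,\qquad M=M_1+M_2,\qquad\mathbb M=\mathbb M_1+\mathbb M_2+M_2M_1 .$$
Condition at the midpoint. With all right-hand sides evaluated at $h$, we get
$$\begin{aligned}q_1(2h)&\le\sqrt2\,q_1+\mu_1+\mu_2+q_1^2,&\qquad\mu_2(2h)&\le2\mu_2+(\mu_1+\mu_2)q_1,\\ q_2(2h)&\le\sqrt2\,q_2+\mu_2+q_1^2,&\mu_3(2h)&\le2\mu_3+\mu_2q_1+\mu_1q_2.\end{aligned}\tag{4.3}$$
Let $Q(h)=\max\big(\sqrt A,\ q_1(h)/\sqrt h,\ \sqrt{\mu_2(h)/h}\big)$. The first line of (4.3) and (4.2) give
$$Q(2h)\le Q(h)+Ca_N+C\sqrt h\,Q(h)^2 .$$
The factors $\sqrt h$ form a geometric series, so induction gives
$$Q(2^Lh)\le\bar Q:=2\big(Q(h)+Ca_NL\big)\qquad\text{whenever }2^Lh\le c\,\bar Q^{-2}. \tag{4.4}$$

*Small scales.* For $h\le\tau_N$ we have $h\|m\|_\infty\le Ca_N\tau_N^{-1/2}h\le Ca_N\sqrt h\le C$. Picard's series gives the first bound in (a), together with $q_2,\mu_2\le Ca_N^2h$ and $\mu_3\le Ca_N^3h^{3/2}$.

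Apply (4.4) from these scales with $L\le CN$. This yields $Q(h)\le CK$ for $h\le2h_*$. The second line of (4.3) then gives
$$q_1\le CK\sqrt h,\qquad q_2\le CK^2h,\qquad\mu_3\le CK^3h^{3/2}\qquad(h\le2h_*). \tag{4.5}$$

*The scale $h_0\in[h_*,2h_*)$.* The entries of $\nabla b_k$ are $Ca_k\tau_k^{-1/2}$ times $k$-blocks, and these are non-resonant when $|k-l|\ge3$. Use Lemma 4.1(a) for the pairs with $|k-l|\le2$, and for the $O(\log^2N)$ pairs with $\tau_{k\vee l}>h_0^2$. Use Lemma 4.1(c) and (4.1) for all other pairs. This gives
$$\Big|\mathbb E_s\iint_{s<r<r'<s+h_0}m(r')\otimes m(r)\Big|\le Ch_0\big(A+a_N^2\log^2N+1\big)\le CAh_0 .$$
Hence $|\mathbb E_s\mathbb M|+\mathbb E_s|M|^2\le CAh_0$. With (4.5), we obtain the sharp bound $Q(h_0)\le C\sqrt A$.

*Large scales.* Only $L\le C\log N$ doublings remain above $h_0$, and $a_N\log N\le C\sqrt A$. So (4.4) completes the proof of (a).

(b) On invertible matrices use the right-invariant metric
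$$\operatorname{dist}(U,U')=\log\big(1+|U'U^{-1}-\mathrm{Id}|\big)\vee\log\big(1+|UU'^{-1}-\mathrm{Id}|\big).$$
By (a) and Chebyshev's inequality, Lemma 2.1 applies to $r\mapsto J_{s,r}$ with $\lambda=C\sqrt{Ah}$. Therefore $\mathbb P_s(|D_{s,t}|\ge e^{3j\lambda}-1)\le3^{-j}$. This gives (b) when $p\lambda$ is small.

(c) Consider an interval whose halves have length $h'\ge h_0$. The conditional means of $D-D_1-D_2$ and of $D^{\otimes2}-D_1^{\otimes2}-D_2^{\otimes2}$ are at most
$$C\big((\mu_1+\mu_2)q_1+q_1^3\big)(h')\le C\big(a_N\sqrt A\,h'+(Ah')^{3/2}\big).$$
Summing over all intervals in the $O(\log N)$ generations gives $O(\mathcal E)$. On the intervals $I$, (4.5) lets us replace $D$ by $M+\mathbb M$ and $D^{\otimes2}$ by $M^{\otimes2}$. The total cost is $CK^3\sqrt{h_0}\,h\le Ch=O(\mathcal E)$. ∎

## 5. Proof of Theorem A

Let $\Phi^N_{s,t}$ be the flow of $\dot\varphi=b^N(t,B_t+\varphi)$. Take $X=Y=B+\Phi^N_{s,\cdot}(x)$ in Section 4, so that $J_{s,t}=\nabla\Phi^N_{s,t}(x)$. Apply Proposition 4.2(b) on consecutive intervals of length $c_p/A_N$ and condition successively. This gives
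$$\mathbb E|\nabla\Phi^N_{s,t}(x)|^p\le C_p\,2^{C_pA_N(t-s)}.$$

Put $\varepsilon=\kappa/10$, fix $p\ge\max(d,4)/\varepsilon$, and let $\ell_N=N/(C_pA_N)$. For $t-s\le\ell_N$ and fixed $\rho$, Morrey's and Markov's inequalities show that
$$|\Phi^N_{s,t}(x)-\Phi^N_{s,t}(y)|\le2^{\varepsilon N}|x-y|^{1-\varepsilon}\qquad(|x|,|y|\le\rho) \tag{5.1}$$
fails with probability at most $C_\rho2^{-3N}$. By Borel–Cantelli, almost surely, for each $\rho$ and all large $N$, (5.1) holds for all $s\le t\le s+\ell_N$ in the grid $2^{-N}\mathbb Z\cap[0,1]$. Fix a path of $B$ for which this and Lemma 3.1 hold.

Let $B+\varphi$ be any solution, adapted or not. For a grid point $r$ let $r^+=r+2^{-N}$. By (3.1),
$$|\varphi_{r^+}-\Phi^N_{r,r^+}(\varphi_r)|\le C2^{-(1+\kappa)N}.$$
Hence, for large $N$ and grid points $s\le t\le s+\ell_N$,
$$\begin{aligned}|\varphi_t-\Phi^N_{s,t}(\varphi_s)|&\le\sum_{s\le r<t}\big|\Phi^N_{r^+,t}(\varphi_{r^+})-\Phi^N_{r^+,t}\big(\Phi^N_{r,r^+}(\varphi_r)\big)\big|\\ &\le C2^{N(1+\varepsilon-(1+\kappa)(1-\varepsilon))}\le2^{-\kappa N/2}.\end{aligned}$$

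Let $Z$ be the difference of two solutions. Combine the last bound with (5.1). For all large $N$,
$$|Z_s|\le2^{-\kappa N/2}\quad\Longrightarrow\quad|Z_t|\le2^{-\kappa N/4}\ \text{ for } s\le t\le (s+\ell_N)\wedge 1. \tag{5.2}$$
Here $s,t$ need not be grid points, since rounding costs only $C2^{-\beta N}$.

Suppose $Z_{s_0}=0$, and let $i$ be large. Apply (5.2) successively with $N=2^j,2^{j-1},\dots,2^{i+1}$. We obtain
$$|Z_t|\le2^{-\kappa2^i/2}\qquad\text{for }\ t-s_0\le\sum_{i<l\le j}\ell_{2^l}.$$
Now $\ell_{2^l}\asymp a_{2^l}^{-2}$, and $\sum_la_{2^l}^{-2}=\infty$ by (1.2) and Cauchy condensation. Letting $j\to\infty$ and then $i\to\infty$ gives $Z\equiv0$.

Existence was shown after Lemma 3.1. Compactness and uniqueness give convergence of the whole approximating sequence, continuity in $x$, and the flow property.

Finally, $\hat B_t=B_{1-t}-B_1$ is an fBm. Time reversal maps solutions for $(b,B)$ to solutions for $(-b(1-t,\cdot),\hat B)$. Applying the result to the reversed equation provides continuous inverses. ∎

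## 6. The two-point motion for the drift of Theorem B

In this section $d\in\{1,2\}$ and $i^*=d+1-i$. The $i$-th component of the drift is $f(x_{i^*})$, where $f=\sum_{k\ge1}f_k$ and $f_k(y)=a_k\tau_k^{H-1/2}\sin(2^ky)$. Let $X,Y$ be weak solutions on $[s_0,1]$ with a common filtration and noise, and let $Z=Y-X$.

We will see that the effective generator of $Z$ is a multiple of $\mathcal L=\sum_iz_{i^*}^2\partial_i^2$. Define
$$\begin{aligned}V(z)&=-\log_2|z|,&\varsigma&=+1&&(d=1),\\ V(z)&=-\tfrac14\log_2(z_1^4+z_1^2z_2^2+z_2^4),&\varsigma&=-1&&(d=2).\end{aligned}$$
Then
$$0\le V(z)+\log_2|z|\le\tfrac14,\qquad\varsigma\,\mathcal LV\ge\tfrac14. \tag{6.1}$$
To check the second bound for $d=2$, put $S=z_1^4+z_2^4$ and $q=z_1^2z_2^2$. Since $S\ge2q$,
$$\mathcal L\log(S+q)=\frac{2S^2+6Sq-8q^2}{(S+q)^2}\ge1 .$$

**Proposition 6.1.** *There are nonnegative processes $\zeta_n$, depending only on $B$ and satisfying $\mathbb E\zeta_n(r)\le Cn^{-3}$, with the following property. Let $n$ be large, and put*
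$$h_n=n^{-1/2}/A_n,\qquad t=s+h_n,\qquad\mathcal G=\{|Z_t-Z_s|\le|Z_s|/2\}.$$
*On the event $\{n\le V(Z_s)<n+1\}$ we have $\mathbb P_s(\mathcal G^c)\le n^{-5/2}$ and*
$$\varsigma\,\mathbb E_s\big[1_{\mathcal G}\big(V(Z_t)-V(Z_s)\big)\big]\ge cn^{-1/2}-C\,\mathbb E_s\int_s^t\zeta_n(r)\,dr. \tag{6.2}$$

*Proof.* We work on the stated event, and use Section 4 with $N=n+\lceil\sqrt n\rceil$ and $h=h_n$. Thus $|Z_s|\asymp2^{-n}$, $Ah\asymp n^{-1/2}$ and $a_N^2h\asymp n^{-3/2}$.

A quantity is *negligible* if it is $O(n^{-p})$ for every $p$. The symbol $\approx$ denotes equality up to $O\big(n^{-3/4}+\mathbb E_s\int_s^t\zeta_n\big)$.

**Step 1: linearization.** Let $R_{u,v}=\sum_{k>N}\int_u^v\big(b_k(Y_r)-b_k(X_r)\big)\,dr$. Then
$$Z_v-Z_u=\int_u^vm(r)Z_r\,dr+R_{u,v},\qquad\|R_{u,v}\|_{2|u}\le Ca_N^22^{-N}\sqrt{v-u},$$
where the bound follows from (2.6).

Put $U_{u,v}=Z_v-J_{u,v}Z_u-R_{u,v}$ and $e(h')=\sup_u\|U_{u,u+h'}\|_{2|u}/h'$. Since $U_{u,v}=\int_u^vm(r)(U_{u,r}+R_{u,r})\,dr$, Gronwall's lemma shows that $e(h')\to0$ as $h'\to0$, for fixed $N$. Bisection gives $U=U_1+U_2+D_2(U_1+R_1)$, so
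$$e(2h')\le\big(1+q_1(h')\big)e(h')+Ca_N^22^{-N}q_1(h')/\sqrt{h'} .$$
By Proposition 4.2(a), along any dyadic sequence below $h$ we have $\sum q_1(h')\le C$ and $\sum q_1(h')/\sqrt{h'}\le N^C$. Hence $\|Z_r-J_{s,r}Z_s\|_{2|s}\le N^C2^{-N}$ for $r\in[s,t]$.

It follows that $\mathbb E_s|Z_r|\le C2^{-n}$. Moreover, with $z=Z_s/|Z_s|$,
$$\Delta:=\frac{Z_t-Z_s}{|Z_s|}=D_{s,t}z+\varrho,\qquad \mathbb E_s|\varrho|^2\text{ negligible}. \tag{6.3}$$

The only nonzero entries of $m$ are $m_{i,i^*}=m_{i^*}$, where
$$m_j(r)=\sum_{k=1}^Na_k\tau_k^{-1/2}\int_0^1\cos\big(2^kX^{\theta,j}_r\big)\,d\theta .$$

**Step 2: the resonant integral.** Call $k$ *central* if $\sqrt n\le k\le n-\sqrt n$. Only $O(\sqrt n)$ indices $k\le N$ are not central. In particular
$$h\sum_{k\text{ central}}a_k^2=n^{-1/2}+O(n^{-1}).$$
For central $k$, every positive power of $\tau_k$ is negligible, and $\delta_k\le\frac12\sqrt{\tau_k}$.

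Let $\Sigma=\int_0^\infty e^{-r^{2H}/2}\,dr$. For $r\ge\sqrt{\tau_k}$ define
$$\zeta_{n,k}(r)=\sum_j\Big|\tau_k^{-1}\,\mathbb E_{r-\sqrt{\tau_k}}\int_{r-\delta_k}^r\cos\big(2^k(B^j_r-B^j_v)\big)\,dv-\Sigma\Big| .$$
Set $\zeta_{n,k}(r)=0$ for smaller $r$, and put $\zeta_n=\sum_{k\text{ central}}a_k^2\zeta_{n,k}$.

The conditional expectation of the cosine is a $2^k$-Lipschitz function of $\mathbb E_{r-\sqrt{\tau_k}}(B^j_r-B^j_v)$. Its mean is $\exp\big(-\frac12((r-v)/\tau_k)^{2H}\big)$. So (2.2) gives
$$\mathbb E\zeta_{n,k}(r)\le N^C\tau_k^{(1-H)/2}+Ce^{-cN^2}.$$
Thus $\mathbb E\zeta_n(r)$ is negligible.

Let $k$ be central, $r\in[s+\sqrt{\tau_k},t]$ and $v\in[r-\delta_k,r]$. Let $\chi_v$ be either $\varphi^{\theta,j}_r-\varphi^{\theta',j}_v$ or its conditional expectation given $\mathcal F_{r-\delta_k}$. Then $2^k\mathbb E_s|\chi_v|\le C2^k(\delta_k^\beta+2^{-n})$, which is negligible because $\beta>H$. Therefore
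$$\Big|\tau_k^{-1}\,\mathbb E_s\int_{r-\delta_k}^r\cos\big(2^k(B^j_r-B^j_v+\chi_v)\big)\,dv-\Sigma\Big|\le\mathbb E_s\zeta_{n,k}(r)+\text{negligible}. \tag{6.4}$$

**Step 3: the quadratic terms.** We claim that
$$\sum_I\mathbb E_s\iint_{v<r,\ v,r\in I}m_j(r)\,m_{j'}(v)\,dv\,dr\approx\tfrac12\Sigma\,n^{-1/2}\,1_{\{j=j'\}}. \tag{6.5}$$
Expand the cosines into exponentials. Their frequencies have lengths $2^k$ and $2^l$ and lie on the coordinate axes. Such a pair is non-resonant unless the two frequencies sum to zero.

The non-resonant pairs with $\tau_{k\vee l}\le h_0^2$ contribute $O(h)$, by Lemma 4.1(c) and (4.1). The other non-resonant pairs, and the resonant pairs with $k$ not central, number $O(\sqrt n)$. By Lemma 4.1(a) they contribute $O(\sqrt n\,a_N^2h)=O(n^{-1})$.

There remain the terms with $j=j'$ and $k=l$ central, namely
$$\tfrac12a_k^2\tau_k^{-1}\cos\big(2^k(X^{\theta,j}_r-X^{\theta',j}_v)\big).$$
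By Lemma 4.1(b), we may restrict to $r-v\le\delta_k$ at a cost $O(h)$. The times $r$ within $\sqrt{\tau_k}$ of the left end of $I$ then make a negligible contribution. For the other times we apply (6.4). This proves (6.5).

**Step 4: the linear term.** We claim that
$$\mathbb E_s\int_s^tm_j(r)\,dr\approx-\tfrac12\Sigma\,n^{-1/2}\,1_{\{d=1\}}. \tag{6.6}$$
As in (4.2), the non-central $k$ contribute $O(a_N\sqrt h+\sqrt n\,a_N^2h)=O(n^{-3/4})$. For central $k$, the contribution of $[s,s+\sqrt{\tau_k}]$ is negligible by (2.5).

Fix a central $k$ and $r\ge s+\sqrt{\tau_k}$. Put $u=r-\delta_k$ and $\bar X^\theta_v=B_v+\mathbb E_u\varphi^\theta_v$. Write $\simeq$ for equality up to $\sqrt{\tau_k}$ times a negligible quantity.

By (3.2), $4^k\|\varphi^\theta_r-\mathbb E_u\varphi^\theta_r\|_{2|u}^2\le N^C\tau_k$. Also $|\mathbb E_u\exp(i2^k\bar X^{\theta,j}_r)|\le e^{-cN^2}$. Taylor expansion around $\bar X^{\theta,j}_r$ therefore gives
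$$\mathbb E_u\cos\big(2^kX^{\theta,j}_r\big)\simeq-2^k\,\mathbb E_u\Big[\sin\big(2^k\bar X^{\theta,j}_r\big)\big(\varphi^{\theta,j}_r-\varphi^{\theta,j}_u\big)\Big].$$

The last increment is a convex combination of the increments for $\theta'=0,1$. For these we have, in the norm $\|\cdot\|_{2|u}$,
$$2^k\big(\varphi^{\theta',j}_r-\varphi^{\theta',j}_u\big)\simeq2^k\sum_{l\le3k/2}\int_u^rf_l\big(\bar X^{\theta',j^*}_v\big)\,dv .$$
Indeed, by (2.6) the terms $l>3k/2$ contribute at most $N^C2^{-k/2}\sqrt{\tau_k}$. By (3.2), replacing $X$ by $\bar X$ in the other terms costs at most $N^C2^k\tau_k^{-3/4}\delta_k^{H+3/2}\le N^C\tau_k^{3/4}$.

Expand the resulting products of sines into exponentials. If the two frequencies do not cancel, their sum has length at least $2^{k-1}$. Since $\max(v-u,r-v)\ge\delta_k/2$, (2.3) bounds the conditional expectation of such a term by $e^{-cN^2}$.

Cancellation requires $l=k$ and $j=j^*$, and the latter means $d=1$. Hence $\mathbb E_u\cos(2^kX^{\theta,j}_r)$ is, up to $\simeq$, a convex combination over $\theta'\in\{0,1\}$ of
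$$-\tfrac12\,1_{\{d=1\}}\,a_k\tau_k^{-1/2}\,\mathbb E_u\int_u^r\cos\big(2^k(\bar X^{\theta,j}_r-\bar X^{\theta',j}_v)\big)\,dv .$$
Multiply by $a_k\tau_k^{-1/2}$, take $\mathbb E_s$ and apply (6.4). Integrating in $r,\theta$ and summing over $k$ gives (6.6).

**Step 5: conclusion.** In Proposition 4.2(c) we have $\mathcal E=O(n^{-3/4})$. The matrix $m(r)m(v)$ is diagonal, with entries $m_{i^*}(r)m_i(v)$. So the contributions (6.5) and (6.6) to $\mathbb E_sD_{s,t}$ both vanish if $d=2$, and they cancel if $d=1$. With (6.3), this yields
$$\mathbb E_s\Delta\approx0,\qquad\mathbb E_s\Delta_i\Delta_{i'}\approx\Sigma\,n^{-1/2}z_{i^*}^2\,1_{\{i=i'\}} .$$

By Proposition 4.2(b) and (6.3), $\mathbb P_s(\mathcal G^c)$ is negligible, and
$$\mathbb E_s\big(|\Delta|^2\wedge|\Delta|^3\big)\le C\,\mathbb E_s\big(|D_{s,t}|^3+|\varrho|^2\big)\le Cn^{-3/4}.$$
Since $V(Z_t)-V(Z_s)=V(z+\Delta)-V(z)$, Taylor's formula gives
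$$1_{\mathcal G}\big(V(Z_t)-V(Z_s)\big)=\nabla V(z)\cdot\Delta+\tfrac12\Delta\cdot\nabla^2V(z)\Delta+O\big(|\Delta|^2\wedge|\Delta|^3\big).$$
The conditional mean of the right side is $\approx\frac12\Sigma\,n^{-1/2}\mathcal LV(z)$. Now (6.1) gives (6.2). ∎

## 7. Proof of Theorem B

### 7.1 A Lyapunov estimate

Keep the setting of Section 6. Since (1.2) fails, $\sum_n1/A_n<\infty$. Put
$$g(y)=A_{\lfloor y\rfloor}^{-1}+\lfloor y\rfloor^{-2},\qquad\Theta(y)=\int_y^\infty g .$$
Then $\Theta$ decreases to $0$, and $\Theta(n)\ge1/n$. Because $a_n^2/A_n=O(1/n)$, we have $g(y')=g(y)(1+O(1/y))$ for $|y'-y|\le2$.

On $\mathcal G$ we have $|V(Z_t)-V(Z_s)|\le2$. Also $g(n)n^{-1/2}=h_n+n^{-5/2}$. Thus Proposition 6.1 implies
$$\varsigma\,\mathbb E_s\big[1_{\mathcal G}\big(\Theta(V(Z_s))-\Theta(V(Z_t))\big)\big]\ge c\big(h_n+\mathbb P_s(\mathcal G^c)\big)-C\,\mathbb E_s\int_s^t\zeta_n. \tag{7.1}$$

Let $s_0\le1/4$ and $0<t_*\le1/2$, and let $n_*$ be a large integer. On $\Omega_0=\{n_*\le V(Z_{s_0})<\infty\}$ define a chain starting from $\sigma_0=s_0$ and $y_0=V(Z_{s_0})$. At step $j$:

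- If $\sigma_j\ge s_0+t_*$, stop (*timeout*).
- Otherwise, if $y_j<n_*$, stop (*exit*).
- Otherwise put $\sigma_{j+1}=\sigma_j+h_{\lfloor y_j\rfloor}$. If $\mathcal G$ holds for this step, put $y_{j+1}=V(Z_{\sigma_{j+1}})$. If not, put $y_{j+1}=y_j$ and stop (*failure*).

After stopping, the chain stays constant. If it never stops, the $\sigma_j$ converge, so the step sizes tend to zero and $y_j\to\infty$.

The $\sigma_j$ are stopping times with countably many values, so (6.2) and (7.1) apply at each step. The steps occupy disjoint time intervals. Hence the total expected error is at most $C\sum_{n\ge n_*}\int_0^1\mathbb E\zeta_n\le Cn_*^{-2}$. Summing (7.1) gives
$$c\,\mathbb E\big[1_{\Omega_0}\big(\sigma_j-s_0+1_{\{\text{failure in the first $j$ steps}\}}\big)\big]\le\varsigma\,\mathbb E\big[1_{\Omega_0}\big(\Theta(y_0)-\Theta(y_j)\big)\big]+Cn_*^{-2}. \tag{7.2}$$

### 7.2 Proof of (i)

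**Nearby solutions separate.** Let $d=2$, so $\varsigma=-1$. Summing (6.2) gives $\mathbb E[1_{\Omega_0\cap\{y_0\le R\}}\,y_j]\le R+C$ for all $j$ and $R$. By Fatou's lemma, $y_j\to\infty$ has probability zero. So the chain stops almost surely.

Since $y_j\ge n_*-2$, the right side of (7.2) is at most $C\Theta(n_*-2)$. Thus timeout or failure has probability at most $C\Theta(n_*-2)/t_*$. By (6.1), $V(z)<n_*$ implies $|z|>2^{-n_*}$. Therefore
$$\mathbb P\Big(Z_{s_0}\ne0,\ \sup_{[s_0,s_0+t_*]}|Z|\le2^{-n_*}\Big)\le\frac{C\,\Theta(n_*-2)}{t_*}. \tag{7.3}$$
This bound is uniform over all pairs of weak solutions, however small their initial distance. For $d>2$ it applies to the first two coordinates, which solve the planar equation.

**A vanishing perturbation of the noise.** Weak solutions exist by Lemma 3.2. Let $X$ be any weak solution from $x$. Let $\mathbb W$ be the law of $B$, and let $\pi_w$ be the conditional law of $X$ given $B=w$.

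Fix $\gamma\in(H,\beta)$. Fix a smooth function $\psi$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$, and put
$$\psi_\delta(t)=\delta^\gamma\psi(t/\delta)\,(1,0,\dots,0).$$
By the spectral representation of fBm, the Cameron–Martin norm of $\psi_\delta$ is at most $C\|\psi_\delta'\|_{\dot H^{H-1/2}(\mathbb R)}=C\delta^{\gamma-H}$. So the law of $B+\psi_\delta$ is equivalent to $\mathbb W$, and converges to it in total variation as $\delta\to0$.

Let $(B,X,Y)$ have the law
$$\mathbb W(dw)\,\pi_w(dX)\,\pi_{w+\psi_\delta}(dY).$$
The restriction of $\pi_w$ to paths on $[0,s]$ is almost surely a function of $w|_{[0,s]}$. By equivalence of the laws, the same is true of $\pi_{w+\psi_\delta}$. Hence $B$ is an fBm for the filtration generated by $(B,X,Y)$.

The path $Y$ solves (1.1) with noise $B+\psi_\delta$, and $\psi_\delta$ is constant after time $\delta$. So $X$ and $Y$ are weak solutions on $[\delta,1]$ with the same noise $B$.

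The law of $(Y,B+\psi_\delta)$ converges in total variation to that of $(X,B)$. By (3.2), the drift parts of $X_\delta$ and $Y_\delta$ are therefore of order $\delta^\beta$ in probability. As $\gamma<\beta$, it follows that $\mathbb P(Y^1_\delta\ne X^1_\delta)\to1$. Applying (7.3) with $s_0=\delta$ gives
$$\limsup_{\delta\to0}\ \mathbb P\Big(\sup_{[0,2t_*]}|Y-X|<2^{-n_*}\Big)\le\frac{C\,\Theta(n_*-2)}{t_*}. \tag{7.4}$$

For bounded measurable $F$, we have $F(\cdot+\psi_\delta)\to F$ in $L^1(\mathbb W)$. This is clear for continuous $F$, and follows in general by approximation and the convergence in total variation. Apply it to $F(w)=\int\phi\,d\pi_w$, with $\phi$ bounded and continuous. It shows that $(X,Y)$ converges in law to a pair $(X,X')$ with law $\int\pi_w\otimes\pi_w\,\mathbb W(dw)$.

The event in (7.4) is open, so the same bound holds for $(X,X')$. Letting $n_*\to\infty$ gives
$$\mathbb P\big(X=X'\text{ on }[0,2t_*]\big)=0 .$$
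Hence, for almost every $w$, the restriction of $\pi_w$ to $[0,2t_*]$ has no atoms. Since $t_*\in(0,1/2]$ is arbitrary, this is the main assertion of (i). The pair $(X,X')$ is a counterexample to pathwise uniqueness. ∎

### 7.3 Proof of (ii)

Let $d=1$, so $\varsigma=1$, and first consider the drift $f$. By Lemma 3.2, take weak solutions with $X_0=0$ and $Y_0=z$, where $z\ne0$ and $V(z)\ge n_*$. Take $s_0=0$ and $t_*=1/2$.

At exit, $\Theta(y_j)\ge1/n_*$. So (7.2) gives
$$\mathbb P(\text{the chain stops})\le Cn_*\,\Theta(V(z))+C/n_* .$$
The right side is arbitrarily small if we choose first $n_*$ large and then $z$ small. If the chain never stops, then $y_j\to\infty$, so $Z$ vanishes at the time $\lim_j\sigma_j\le1/2$.

Thus, for almost every path of $B$, there are two solutions with drift $f$ that start at different points and meet. Continue them identically up to time $1$, and reverse time. This gives two distinct solutions with the same initial point, for the drift $-f$ and the noise $\hat B_t=B_{1-t}-B_1$. The map $B\mapsto\hat B$ is a measure-preserving involution, so (ii) follows. ∎
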